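\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,mathtools,tikz-cd}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Fm}{Fm}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sm}{\smallsetminus}
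\newcommand{\rel}{\;\mathrm{rel}\;}

\begin{document}

\title{Smoothing families of 4-manifolds after stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smoothing theory holds for families of compact 4-manifolds after stabilization by $S^2\times S^2$: in the limit, the space of smooth structures is weakly equivalent to the space of vector bundle structures on the tangent microbundle.
This extends the stable smoothing theorems of Lashof--Shaneson and Freedman--Quinn from path components to all homotopy groups.
In particular, every formally smooth bundle of 4-manifolds over a finite complex is stably smoothable.
\end{abstract}

\maketitle

\section{Introduction}

In dimensions at least five, smoothing a manifold, or a whole family of manifolds, is a problem about tangent bundles.
In dimension four this is false, but for a single manifold it becomes true after connected sum with enough copies of $S^2\times S^2$.
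Does the same happen for families?

We show that it does, for any number of parameters and with no assumption on the fundamental group or on orientability.
This provides the parametrized stable smoothing theory whose absence was pointed out by Gomez-Lopez and Kupers \cite[Remark~1.1]{GLK}.

Let $M$ be a compact connected topological 4-manifold with nonempty boundary, and fix a product smooth structure on a collar of $\partial M$.
For a closed manifold, first delete an open ball, which serves as the site of the connected sums.
Put $M_0=M$, and obtain $M_{g+1}$ from $M_g$ by attaching $(\partial M\times I)\#(S^2\times S^2)$.
Thus $M_g\cong M\# g(S^2\times S^2)$.

A \emph{formal smoothing} is a vector bundle structure on the tangent microbundle, or equivalently a lift of its classifying map from $B\TOP(4)$ to $B\OO(4)$.
Let $\Sm_\partial(M_g)$ and $\Fm_\partial(M_g)$ be the spaces of smoothings and of formal smoothings which are standard near the boundary.
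The latter is the space of sections, rel boundary, of a bundle over $M_g$ with fiber $\TOP(4)/\OO(4)$.
Precise models are given in Section~\ref{subsection:spaces}.

\begin{theoremalpha}\label{theorem:main}
For every compact connected topological 4-manifold $M$ with nonempty boundary, the natural map
\[
\colim_{g}\Sm_\partial(M_g)\longrightarrow\colim_{g}\Fm_\partial(M_g)
\]
is a weak homotopy equivalence.
\end{theoremalpha}

Consider topological bundles $\cM\to B$ with fiber $M$ over a compact polyhedron, trivialized near the boundary.
They have fiberwise stabilizations $\cM_g\to B$.
A formal smoothing of $\cM$ is a vector bundle structure on its vertical tangent microbundle.
All structures, maps and homotopies are standard near the boundary.

\begin{corollaryalpha}\label{corollary:bundles}
\leavevmode
\begin{enumerate}
\item Given a formal smoothing of $\cM$, there is a $g$ such that $\cM_g$ has a smooth bundle structure which induces the stabilized formal smoothing up to homotopy.
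\item Let $f\colon\cM\to\cM'$ be a fiberwise homeomorphism of smooth bundles which preserves the formal smoothings up to homotopy.
Then some stabilization of $f$ is fiberwise isotopic to an isomorphism of smooth bundles.
\end{enumerate}
\end{corollaryalpha}

Theorem~\ref{theorem:main} also determines the stable difference between diffeomorphism and homeomorphism groups, and gives a stable form of Morlet's theorem in dimension four.
The quotients $\Homeo/\Diff$ below are homotopy quotients.

\begin{corollaryalpha}\label{corollary:morlet}
If $M$ is smooth, then for all $k\ge1$,
\[
\colim_g\pi_k\bigl(\Homeo_\partial(M_g)/\Diff_\partial(M_g)\bigr)\cong\colim_g\pi_k\Fm_\partial(M_g).
\]
For $M=D^4$, this group $G_k$ lies in an exact sequence
\[
0\to\pi_{k+4}(\TOP(4)/\OO(4))\to G_k\to\bigoplus_{\mathbb N}\pi_{k+2}(\TOP(4)/\OO(4))\to0.
\]
\end{corollaryalpha}

There is a counterpart for embedding spaces, which applies for instance to thickened surfaces.
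See Corollary~\ref{corollary:embeddings}.
Our arguments give no bound on the number of stabilizations.

\subsection*{Related work}

Parametrized smoothing theory in high dimensions is due to Morlet, Burghelea and Lashof \cite{BL}, and Kirby and Siebenmann \cite[Essay~V]{KS}.
Its immersion-theoretic form also applies to open 4-manifolds; see \cite{Las,LT} and Theorem~\ref{theorem:open} below.
For compact 4-manifolds it fails already on $\pi_0$, by Donaldson's theorem \cite{Don}, so Theorem~\ref{theorem:main} is false without stabilization.
Konno \cite{Kon} surveys the failures that gauge theory detects in families.

Following Knudsen and Kupers \cite{KnK}, Lin and Xie \cite{LX} divide exotic phenomena into two types.
Type~I separates smooth from formally smooth objects, and Type~II separates formally smooth from topological ones.
They show that Watanabe's disk bundles \cite{Wat} are of Type~II.
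Theorem~\ref{theorem:main} says that no phenomenon of Type~I survives all stabilizations.

On path components, Theorem~\ref{theorem:main} is the stable smoothing theorem of Lashof and Shaneson \cite{LS} and Freedman and Quinn \cite[Section~8.6]{FQ}.
The closest result in the next degree is due to Orson, Powell and Randal-Williams \cite[Corollary~C]{OPRW}, who build on work of Quinn, Gabai, and Galvin and Nonino.
They prove that diffeomorphisms joined by a topological isotopy with vanishing Kirby--Siebenmann invariant are stably smoothly isotopic.
For surfaces, see the stable existence theorem of Cha and Kim \cite[Theorem~D]{CK23} and the stable isotopy results of Galvin, Orson and Powell \cite{GOP}.
We know of no earlier stable smoothing theorem for the higher homotopy groups.
None of these stable results is used in our proof.

\subsection*{Proof strategy}

We start from the method of Cha and Kim \cite{CK26}.
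They compare smooth and topological embeddings of a surface through restriction fibrations over thickened arcs, whose cores have codimension three, and they treat the remaining 2-dimensional piece with a geometric dual.
We apply these two steps to the homotopy fiber $\cF(X)$ of the map from smoothings to formal smoothings of $X$.

First, restriction fibrations over thickened circles show that deleting a circle from $X$ does not change $\cF(X)$.
Second, surgery on a sphere turns a geometric dual into a disk bounded by a circle.
It follows that the complements of two spheres with a common dual have the same $\cF$.
In an infinitely stabilized manifold, this lets us trade any $S^2\times S^2$ summand for a distant one, so that $\cF$ does not see the summand.

From this we deduce that $\cF$ is unchanged when an end homeomorphic to $S^3\times\R$ is shortened, however exotic its smooth structure may be.
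As a consequence, restricting smoothings to a punctured neighborhood of a point is a fibration.
Its total space and base are described by the classical theory for open manifolds, and its fiber gives the space we want.

\subsection*{Organization of the paper}

Section~\ref{section:preliminaries} sets up the smoothing spaces and a criterion for recognizing fibrations.
Section~\ref{section:circles} treats circles, and Section~\ref{section:duals} treats dual spheres and ends.
Theorem~\ref{theorem:main} and its corollaries are proved in Section~\ref{section:stabilized}.

\section{Preliminaries on smoothing spaces}\label{section:preliminaries}

\subsection{Smoothings and formal smoothings}\label{subsection:spaces}

\subsubsection*{Spaces of families}

All polyhedra are compact.
We describe a \emph{space} $Z$ by its sets $Z(P)$ of $P$-families, where $P$ is a polyhedron.
Families pull back along continuous maps, and families on two subpolyhedra which agree on the intersection glue uniquely.
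Then $Z(\Delta^\bullet)$ is a Kan complex, to which homotopical terms refer.
A \emph{fibration} is a map with the homotopy lifting property for polyhedra.
An \emph{equivalence} is a weak homotopy equivalence.
Filtered colimits preserve equivalences.

\subsubsection*{Smoothings}

Let $X$ be a topological 4-manifold without boundary, and let $P$ be locally compact.
A \emph{fiberwise smoothing} of an open subset of $P\times X$ is a maximal atlas of open embeddings $P'\times O\to P\times X$ over $P$, with $P'\subset P$ and $O\subset\R^4$ open.
The transition maps must be smooth in the $O$ variable, and all their derivatives in that variable must be jointly continuous.
The $P$-families of $\Sm(X)$ are the fiberwise smoothings of $P\times X$.
To glue families over $P_1$ and $P_2$, one matches charts by extending their transition map from $P_1\cap P_2$ using a local retraction.

Families of open embeddings act by pullback, and smoothings glue along open subsets of $X$.
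Equality of families always means equality of atlases, which is stronger than equality of their members.
For instance, a family of homeomorphisms preserves a constant family of smoothings exactly when it is a $C^\infty$-continuous family of diffeomorphisms.

\subsubsection*{Formal smoothings}

A $P$-family in $\Fm(X)$ is a germ, along $P\times(\text{diagonal})$, of a fiberwise smoothing of $(P\times X)\times X\to P\times X$.
Pullback along $P\times X\to P$ defines an injective map
\[
d\colon\Sm(X)\longrightarrow\Fm(X).
\]
We call the elements of its image \emph{genuine}.
A fiberwise exponential map identifies a fiberwise smooth microbundle with a vector bundle, up to contractible choice.
Thus $\Fm(X)$ and its relative versions are models for the section spaces in the introduction; compare \cite[Essay~V, \S\S1--2]{KS}.

A homotopy of formal smoothings can be \emph{damped} by a function $\lambda\colon X\to I$, by pulling it back along $(p,t,x)\mapsto(p,\lambda(x)t,x)$.
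Hence restriction of formal smoothings to their germs near a closed set, or at an end, is a fibration.

\subsubsection*{Supports}

Let $\Phi$ be $\Sm$ or $\Fm$.
If a smoothing $\sigma$ is given near a closed set $A$, then $\Phi(X\rel A)$ consists of the families equal to $\sigma$ near $A$.
If $\sigma$ is given outside a compact set, then $\Phi_c(X)$ consists of the families equal to $\sigma$ outside some compact set.
Similarly, each family in $\Homeo_c(X)$ or $\Diff_c(X)$ is supported in a single compact set.
In the introduction, $\Phi_\partial(M_g)$ means $\Phi_c(\inte M_g)$.

\subsection{A criterion for fibrations}

A map $\pi\colon Z\to B$ is a \emph{microfibration} if, for each polyhedral pair $(P,P_0)$ and each $P$-family in $B$, any lift over $P_0$ extends to a lift over a neighborhood of $P_0$.
For topological spaces, the following lemma is due to Weiss \cite{Wei} and Raptis \cite{Rap}.
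We include a proof for our spaces.

\begin{lemma}\label{lemma:criterion}
Let $\pi\colon Z\to B$ be a microfibration.
\begin{enumerate}
\item If all fibers are weakly contractible, then every family in $B$ lifts to $Z$.
\item Suppose that for each $g\in B(Q)$, each point of $Q$ has a neighborhood $Q'$ with the following property.
There are a space $T$ and a map $j\colon Q'\times T\to Z$ covering $g$ such that $j_q\colon T\to\pi^{-1}(g_q)$ is an equivalence for all $q\in Q'$.
Then $\pi$ is a fibration.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g\in B(I^n)$ and let $(P,P_0)$ be a polyhedral pair.
We show by induction on $n$ that any lift of $g\circ\mathrm{pr}$ over $P_0\times I^n\cup P\times\partial I^n$ extends over $P\times I^n$.
The case $(P,P_0)=(*,\emptyset)$ then gives (1), one simplex at a time.

The case $n=0$ is the hypothesis.
For $n>0$, put $R=P\times I^{n-1}$ and $R_0=P_0\times I^{n-1}\cup P\times\partial I^{n-1}$, so that the lift is given on $R_0\times I\cup R\times\partial I$.
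For each $t\in I$, it extends over $R\times t$ by induction, and hence over a neighborhood of $R\times t$.
So there are $0=t_0<\dots<t_m=1$ and extensions $f_i$ over neighborhoods of $R\times[t_{i-1},t_i]$.

For $0<i<m$, the inductive hypothesis for $(P\times I,P_0\times I\cup P\times\partial I)$ gives a vertical homotopy from $f_i$ to $f_{i+1}$ over $R\times t_i$, rel $R_0$.
The microfibration property extends it to such a homotopy $\{G_s\}$ over $R\times[t_i,t_i+\delta]$, for some small $\delta>0$.
On this interval, join $f_i$ to $f_{i+1}$ by using $G_{(t-t_i)/\delta}$ over $R\times t$.

(2) It suffices to treat the pullback along each $g$, and homotopy lifting is local in $Q$.
So assume that $B=Q'$.
Let $\widetilde Z$ be the space of triples $(z,y,\omega)$, where $z\in Z$, $y\in T$, and $\omega$ is a vertical path from $z$ to $j(\pi z,y)$.
The fibers of $\widetilde Z\to Z$ are homotopy fibers of the maps $j_q$, so they are weakly contractible.
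This projection is also a microfibration.
Indeed, given $z$ over $P$ and $(y,\omega)$ over $P_0$, extend $y$ over a neighborhood $P'$ by a retraction.
Then $\omega$ is prescribed on $P_0\times I\cup P'\times\partial I$, and it extends over a neighborhood of this set, which contains $P''\times I$ for a neighborhood $P''$ of $P_0$.

Now let $g\colon P\times I\to Q'$ have a lift over $P\times0$.
Extend this to a lift $z$ over $P\times[0,\delta]$, and use (1) to choose $(y,\omega)$ for $z$.
A lift of $g$ is given by $\omega_{t/\delta}(p,t)$ for $t\le\delta$, and by $j(g(p,t),y(p,\delta))$ for $t\ge\delta$.
\end{proof}

\subsection{Local triviality and open 4-manifolds}

We use two forms of topological isotopy extension, from \cite[Theorem~5.1]{EK} and \cite[\S6]{Sie}.
\begin{enumerate}
\item[(a)] Let $C\subset O\subset X$, with $C$ compact and $O$ open.
Every embedding $O\to X$ sufficiently close to the inclusion agrees near $C$ with a homeomorphism of $X$ supported in a fixed compact set.
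This homeomorphism depends continuously on the embedding, and is the identity for the inclusion.
\item[(b)] For a $(P\times I)$-family $e$ of germs of open embeddings into $X$ near a compact set, there is a family $h$ in $\Homeo_c(X)$ with $h_{p,0}=\mathrm{id}$ and $e_{p,t}=h_{p,t}e_{p,0}$.
\end{enumerate}

\begin{lemma}\label{lemma:local}
Let $\tau$ be a $P$-family in $\Sm(X)$, and let $C\subset X$ be compact.
Let $\rho$ retract a neighborhood of a subpolyhedron $P_0\subset P$ onto $P_0$.
Over a smaller neighborhood of $P_0$, there is a family $h$ in $\Homeo_c(X)$, equal to the identity over $P_0$, such that $h^*\tau=\rho^*\tau$ near $C$.
If $\tau$ is constant outside a compact set, the equality can be achieved on all of $X$.
\end{lemma}

\begin{proof}
Choose a relatively compact open set $O\supset C$.
Finitely many charts and cutoff functions give a fiberwise smooth map $\iota\colon P\times X\to\R^n$ such that every $\iota_p$ embeds a fixed compact neighborhood $C'$ of $\overline O$.
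For $p$ near $P_0$, project $\iota_{\rho(p)}(O)$ to $\iota_p(C')$ by taking nearest points.
By the implicit function theorem, this defines a family of open embeddings $\varphi_p\colon O\to X$ with $\varphi^*\tau=\rho^*\tau$.
It is the inclusion over $P_0$, so (a) provides $h$.

Suppose that $\tau$ is constant outside a compact set $C_0$, and enlarge $C$ so that $C_0\subset\inte C$.
Cover $P\times C_0$ by charts lying in $P\times\inte C$, and use constant charts elsewhere.
Then $\iota_p$ is independent of $p$ outside $C$.
So $\varphi_p$ is the identity on $O\sm C$, and its extension by the identity is the required homeomorphism.
\end{proof}

The last assertion is Ehresmann's theorem: a family in $\Sm_c(X)$ is a smooth bundle.
In particular, for each $(P\times I)$-family $\tau$ in $\Sm_c(X)$, there is a family $h$ in $\Homeo_c(X)$ with
\begin{equation}\label{equation:ehresmann}
h_{p,0}=\mathrm{id},\qquad \tau_{p,t}=(h_{p,t})_*\tau_{p,0}.
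\end{equation}

The next result is the classical smoothing theorem for open manifolds.

\begin{theorem}\label{theorem:open}
Let $A\subset X$ be a closed, locally flat, codimension zero submanifold with compact boundary, possibly empty, with a smoothing given near $A$.
If $X\sm\inte A$ is connected and noncompact, then $d\colon\Sm(X\rel A)\to\Fm(X\rel A)$ is an equivalence.
\end{theorem}

\begin{proof}
We apply Gromov's theorem \cite[Section~2.2.2]{Gro}; its simplicial form for topological manifolds is in \cite[Essay~V, Appendix~A]{KS}.
It concerns a sheaf of spaces on which families of open embeddings act by pullback, and for which restriction between germs near compact sets is a microfibration.
It states that, for $(X,A)$ as above, the map from this sheaf to its sheaf of germs along the diagonal is an equivalence rel $A$.
(For the smooth form of the theorem, give $X\sm\inte A$ an auxiliary smooth structure by \cite[Section~8.2]{FQ}.)

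For $\Sm$, the sheaf of germs along the diagonal is $\Fm$, so only the microfibration condition needs to be checked.
Let $C'\subset C$ be compact, let $\tau$ be a $P$-family on a neighborhood $O$ of $C'$, and let $\tilde\tau$ extend $\tau|_{P_0}$ to a neighborhood of $C$ containing $O$.
Apply Lemma~\ref{lemma:local} in $O$ to a compact neighborhood of $C'$.
Then $h_*\rho^*\tilde\tau$ is the required lift near $P_0$.
\end{proof}

\section{Circles in 4-manifolds}\label{section:circles}

A \emph{partially smooth manifold} is a connected noncompact topological 4-manifold $X$ without boundary, together with a formal smoothing $\xi$ and a compact set $K$, such that $\xi$ is a genuine smoothing $\sigma$ on $X\sm K$.
Smooth submanifolds of $X$ are understood to lie in $X\sm K$.
Let $\cF(X)$ be the homotopy fiber of
\[
d\colon\Sm_c(X)\longrightarrow\Fm_c(X)
\]
over $\xi$.
Extension by $\sigma$ makes $\cF$ covariant for open embeddings which are the identity near $K$ and smooth away from $K$.
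An isotopy of such embeddings induces a homotopy.
Since families have compact support, $\cF$ takes increasing unions to colimits.

This section establishes the following invariance property.

\begin{theorem}\label{theorem:circles}
Let $X$ be partially smooth.
Let $\Gamma\subset X$ be a smooth closed disk of any dimension, or a smooth circle with trivial normal bundle.
Then $\cF(X\sm\Gamma)\to\cF(X)$ is an equivalence.
\end{theorem}

It plays the role of the low-degree comparisons for arcs and bicollars in \cite{CK26}.
For arcs in $D^4$, a comparison in all degrees is given by Salvatore and Turchin \cite{ST}.

Let $(H,\sigma_H)$ be a compact connected smooth 4-manifold with nonempty connected boundary.
Attach an external open collar, and regard all structures on $H$ as germs near $H$.
Let $\Emb^t(H,X)$ be the space of germs of open embeddings.
For a smoothing $\tau$ of $X$, let $\Emb^s(H,(X,\tau))$ be the subspace defined by $e^*\tau=\sigma_H$.
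It is equivalent to the usual smooth embedding space.

Codimension three enters only through the next lemma, whose argument follows Knudsen and Kupers \cite{KnK}.

\begin{lemma}\label{lemma:calculus}
Let $H$ be $D^4$ or $S^1\times D^3$.
Let $V\to V'$ be a smooth open embedding of 4-manifolds which is topologically isotopic, through embeddings, to a homeomorphism.
Then $\Emb^s(H,V)\to\Emb^s(H,V')$ is an equivalence.
\end{lemma}

\begin{proof}
The embedding induces equivalences on all ordered configuration spaces.
For $H=D^4$, the embedding spaces are equivalent to the frame bundles, so the claim follows.

Since $4-1\ge3$, the convergence theorem of Goodwillie, Klein and Weiss \cite[Theorem~2.3]{GW}, \cite{GK} gives a natural equivalence
\[
\Emb^s(S^1,V)\simeq\operatorname*{holim}_k\ \operatorname*{holim}_{O\in\mathcal O_k}\Emb^s(O,V).
\]
Here $\mathcal O_k$ is the poset of disjoint unions of at most $k$ open intervals in $S^1$.
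If $O$ has $i$ components, then $\Emb^s(O,V)$ is equivalent to the space of $i$ distinct ordered points of $V$, each with a nonzero tangent vector.
So $V\to V'$ induces an equivalence on each term, and therefore on $\Emb^s(S^1,-)$.
Finally, $\Emb^s(S^1\times D^3,V)\to\Emb^s(S^1,V)$ is a fibration whose fibers are equivalent to spaces of normal framings.
These are the same in $V$ and $V'$.
\end{proof}

Define
\begin{align*}
\Sm^H(X)&=\{(\tau,e)\in\Sm(X)\times\Emb^t(H,X)\mid e^*\tau=\sigma_H\},\\
\Fm^H(X)&=\{(\eta,e,\omega)\mid\eta\in\Fm(X),\ e\in\Emb^t(H,X),\ \omega\text{ a path from }e^*\eta\text{ to }\sigma_H\},
\end{align*}
where $\omega$ is a path in $\Fm(H)$.
Define $\Sm_c^H(X)$ and $\Fm_c^H(X)$ by requiring $\tau$ and $\eta$ to have compact support.
Using constant paths, $d$ extends to these spaces.

All four spaces fiber over $\Emb^t(H,X)$, by isotopy extension (b).
The fiber of $\Sm^H(X)$ over $e$ is $\Sm(X\rel e(H))$, where $e(H)$ carries $e_*\sigma_H$.
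The fiber of $\Fm^H(X)$ is a homotopy fiber of the fibration $e^*\colon\Fm(X)\to\Fm(H)$, so the inclusion of $\Fm(X\rel e(H))$ into it is an equivalence.
The same holds with compact supports.
Thus, for $\Phi=\Sm$ and $\Fm$, we have homotopy fiber sequences
\begin{gather}
\Phi(X\rel e(H))\longrightarrow\Phi^H(X)\longrightarrow\Emb^t(H,X),\label{equation:restriction}\\
\Phi_c(X\sm e(H))\longrightarrow\Phi_c^H(X)\longrightarrow\Emb^t(H,X).\label{equation:restriction-compact}
\end{gather}
The projection $\Fm^H(X)\to\Fm(X)$ is a fibration by construction.
Its genuine analogue is the main point of the proof.

\begin{lemma}\label{lemma:forget}
Let $X$ be the interior of a compact topological 4-manifold, and let $H$ be $D^4$ or $S^1\times D^3$.
Then $\Sm^H(X)\to\Sm(X)$ is a fibration.
\end{lemma}

\begin{proof}
Given $\tau$ over $P$ and $e$ over $P_0$, apply Lemma~\ref{lemma:local} to a compact set containing all $e_p(H)$.
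The embeddings $h_pe_{\rho(p)}$ extend $e$ to a lift near $P_0$.
So the map is a microfibration.

Let $\tau$ be a $Q$-family, and let $q_0\in Q$.
Let $X'\subset X$ be the complement of a closed collar of the boundary.
Lemma~\ref{lemma:local} gives homeomorphisms $h_q$, for $q$ near $q_0$, with $h_q^*\tau_q=\tau_{q_0}$ on $X'$.
Put $T=\Emb^s(H,(X',\tau_{q_0}))$ and $j(q,e)=(\tau_q,h_qe)$.
The smooth embedding $h_q\colon(X',\tau_{q_0})\to(X,\tau_q)$ is topologically isotopic to a homeomorphism, so $j_q$ is an equivalence by Lemma~\ref{lemma:calculus}.
Now apply Lemma~\ref{lemma:criterion}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:circles}]
The set $\Gamma$ is a decreasing intersection of smooth submanifolds $H$ diffeomorphic to $D^4$ or $S^1\times D^3$.
So it suffices to treat $\cF(X\sm H)\to\cF(X)$.
By exhausting $X$, we may also assume that it is the interior of a compact connected manifold with nonempty boundary.

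By Theorem~\ref{theorem:open}, $\Sm(X)\to\Fm(X)$ is an equivalence.
The same theorem applies to every fiber in \eqref{equation:restriction}, because $\partial H$ is connected and hence so is $X\sm\inte e(H)$.
Thus $\Sm^H(X)\to\Fm^H(X)$ is an equivalence as well.
By Lemma~\ref{lemma:forget}, it follows that $d$ maps the fiber of $\Sm^H(X)\to\Sm(X)$ over any $\tau$ by an equivalence to the fiber of $\Fm^H(X)\to\Fm(X)$ over $d\tau$.

Now consider the diagram
\[
\begin{tikzcd}
\Sm_c(X\sm H)\ar[r]\ar[d]&\Sm_c^H(X)\ar[r]\ar[d]&\Sm_c(X)\ar[d]\\
\Fm_c(X\sm H)\ar[r]&\Fm_c^H(X)\ar[r]&\Fm_c(X).
\end{tikzcd}
\]
The horizontal maps on the right are pullbacks of the two fibrations just compared, so they have the same fibers as those fibrations.
Hence the right square is homotopy cartesian.
The left square is homotopy cartesian by \eqref{equation:restriction-compact}.
Therefore the outer vertical maps have equivalent homotopy fibers over $\xi$.
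\end{proof}

\section{Dual spheres and cylindrical ends}\label{section:duals}

A \emph{dual pair} $(a,b)$ consists of two smoothly embedded 2-spheres with trivial normal bundles which meet transversely in a single point.
A \emph{cylindrical end} of $X$ is an open subset $E$ with a homeomorphism $E\cong S^3\times(0,\infty)$, such that $S^3\times[r,\infty)$ is closed in $X$ for every $r>0$.
The homeomorphism need not be smooth.
Write $X_{<r}=X\sm(S^3\times[r,\infty))$.
Our aim here is the following statement.

\begin{proposition}\label{proposition:end}
Let $X$ be a connected topological 4-manifold without boundary, with a cylindrical end $E$.
Let $\sigma$ be a smoothing of the complement in $X$ of a compact subset of $X_{<1}$.
Suppose that for every compact $C\subset X$, some dual pair is disjoint from $C\cup E$.
Then $\Sm_c(X_{<1})\to\Sm_c(X)$ is an equivalence.
\end{proposition}

We work with one homotopy set at a time.
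For a partially smooth $X$, let $\Pi(X)$ denote either $\pi_0\cF(X)$ or, when $K=\emptyset$, the group $\pi_k\cF(X)$ for a fixed $k\ge1$.
In the second case the basepoint is the given smoothing with the constant path, and all embeddings below preserve it.
The lemmas of this section hold for each choice of $\Pi$.

For a smooth framed link $\gamma\subset X$, let $X_\gamma$ be the result of surgery.
We form it by replacing each $S^1\times\R^3$ with $\R^2\times S^2$, using polar coordinates to identify $S^1\times(\R^3\sm0)$ with $(\R^2\sm0)\times S^2$.
Thus $X\sm\gamma$ is also the complement of the new spheres in $X_\gamma$.
Theorem~\ref{theorem:circles} defines a map
\[
s_\gamma\colon\Pi(X)\xleftarrow{\ \cong\ }\Pi(X\sm\gamma)\longrightarrow\Pi(X_\gamma).
\]

Conversely, let $(a,b)$ be a dual pair in $X$, and choose a tubular neighborhood of $a$ which meets $b$ in a fiber.
Surgery on $a$ gives a manifold $X'$ and a circle $\gamma$.
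The set $\Delta=\gamma\cup(b\sm a)$ is a smooth disk bounded by $\gamma$, and
\begin{equation}\label{equation:disk}
X\sm a=X'\sm\gamma,\qquad X\sm(a\cup b)=X'\sm\Delta.
\end{equation}

\subsection{Removing a dual pair}

The next two lemmas are a form of the light bulb trick \cite{Gab}.
The use of a dual to pass from surfaces to 1-manifolds is as in Kosanovi\'c and Teichner \cite{KT}, and the use of circles to move summands goes back to Wall \cite{Wal}.

\begin{lemma}\label{lemma:dual}
For a dual pair $(a,b)$ in a partially smooth $X$, the map $\Pi(X\sm(a\cup b))\to\Pi(X\sm a)$ is bijective.
\end{lemma}

\begin{proof}
By \eqref{equation:disk} and Theorem~\ref{theorem:circles}, both sides map bijectively to $\Pi(X')$.
\end{proof}

Call $X$ \emph{saturated} if $X\sm K$ is connected and every compact subset of $X$ is disjoint from some dual pair.
This property is preserved by surgery on circles and by deleting smooth 2-spheres.

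\begin{lemma}\label{lemma:summand}
Let $(a,b)$ be a dual pair in a saturated $X$.
Then $\Pi(X\sm a)\to\Pi(X)$ is bijective.
\end{lemma}

\begin{proof}
Put $S=a\cup b$.
By Lemma~\ref{lemma:dual}, it suffices to treat $\Pi(X\sm S)\to\Pi(X)$.

\smallskip
\noindent\textbf{Claim.}
\emph{Let $(a',b')$ be a dual pair such that $S'=a'\cup b'$ is disjoint from $S$.
There is a bijection $\theta\colon\Pi(X\sm S')\to\Pi(X\sm S)$ which commutes with the maps from $\Pi(X\sm(S\cup S'))$ and with the maps to $\Pi(X)$.}
\smallskip

Surgery on $a$ and $a'$ gives a manifold $X'$ with disjoint disks $\Delta$ and $\Delta'$ as in \eqref{equation:disk}.
Since $X'\sm K$ is connected, they lie in the interior of a smooth 4-ball $D$.
Let $\widehat D\subset X$ be the compact submanifold with $X\sm\widehat D=X'\sm D$.
It is connected, and its interior contains $S\cup S'$.
The map
\begin{equation}\label{equation:ball}
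\Pi(X\sm\widehat D)\longrightarrow\Pi(X\sm(S\cup S'))
\end{equation}
is bijective, since both sides map bijectively to $\Pi(X')$ by Theorem~\ref{theorem:circles}.

Tube $b$ to $b'$ inside $\widehat D\sm(a\cup a')$, along an arc whose interior misses $b\cup b'$.
This gives a sphere $c$ such that both $(a,c)$ and $(a',c)$ are dual pairs.
By Lemma~\ref{lemma:dual}, each inclusion in the chain
\begin{multline*}
X\sm S'\ \subset\ X\sm a'\ \supset\ X\sm(a'\cup c)\ \subset\ X\sm c\\
\supset\ X\sm(a\cup c)\ \subset\ X\sm a\ \supset\ X\sm S
\end{multline*}
induces a bijection on $\Pi$.
Let $\theta$ be the resulting bijection.
All seven sets lie between $X\sm\widehat D$ and $X$, so the claim follows from \eqref{equation:ball}.

Any element of $\Pi(X)$ has a compactly supported representative, so it comes from $\Pi(X\sm S')$ for a suitable $S'$.
By the claim, it comes from $\Pi(X\sm S)$.
This proves surjectivity.

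Suppose that $x,y\in\Pi(X\sm S)$ agree in $\Pi(X)$.
Choose $S'$ disjoint from $S$ and from the supports of representatives of $x$ and $y$ and of a homotopy between them.
Then $x$ and $y$ lift to elements of $\Pi(X\sm(S\cup S'))$ which agree in $\Pi(X\sm S')$.
Applying $\theta$ gives $x=y$.
\end{proof}

\subsection{Surgeries and 2-handles}

\begin{lemma}\label{lemma:surgery}
Let $X$ be saturated, and let $V\subset X\sm K$ be open and simply connected.
Let $\gamma\subset V$ be a framed link such that $V_\gamma$ is spin.
Then $s_\gamma\colon\Pi(X)\to\Pi(X_\gamma)$ is bijective.
\end{lemma}

\begin{proof}
By general position, the components of $\gamma$ bound disjoint smooth disks in $V$.
So $V_\gamma$ is the connected sum of $V$ with $S^2$-bundles over $S^2$, and the new spheres $a_i$ are fibers of these bundles.
The bundles are trivial because $V_\gamma$ is spin.
Hence the $a_i$ belong to disjoint dual pairs.
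Since $X\sm\gamma=X_\gamma\sm\bigcup a_i$, the result follows by applying Lemma~\ref{lemma:summand} to one $a_i$ at a time.
\end{proof}

The doubling argument in the next proof is borrowed from Galatius and Randal-Williams \cite{GRW}.
Krannich and Kupers \cite{KrK} prove a related invariance property for their structure spaces in high dimensions.

\begin{lemma}\label{lemma:handles}
Let $C$ be a 4-manifold with compact smooth boundary $Y$, whose interior is partially smooth, compatibly with a smooth collar of $Y$.
Suppose that $C\sm K$ is connected and that each compact subset of $C$ misses some dual pair.
Let $W$ be a smooth cobordism obtained from $Y\times I$ by attaching 2-handles.
Suppose that $Y$ has a simply connected open neighborhood $V$ in $C\sm K$ such that $V\cup_YW$ is spin.
Then $\Pi(\inte C)\to\Pi(\inte(C\cup_YW))$ is bijective.
\end{lemma}

\begin{proof}
Let $\overline W$ be the reflected cobordism, and consider
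\[
\Pi(\inte C)\xrightarrow{\ \alpha\ }\Pi(\inte(C\cup W))\xrightarrow{\ \beta\ }\Pi(\inte(C\cup W\cup\overline W)).
\]
The double $W\cup\overline W$ is obtained from $Y\times I$ by surgery on the attaching link $\gamma\subset Y\times\frac12$ of the handles.
This is seen from the boundary of $W\times I$, which is obtained from $Y\times I\times I$ by attaching 5-dimensional 2-handles along $\gamma$.

Put $U=\inte(C\cup Y\times I)$.
Then $\beta\alpha$ is the composition of $\Pi(\inte C)\to\Pi(U)$ with $s_\gamma\colon\Pi(U)\to\Pi(U_\gamma)$.
The first map is bijective by isotopy invariance.
The second is bijective by Lemma~\ref{lemma:surgery}, since doubling the spin structure on $W$ shows that $V\cup W\cup\overline W$ is spin.
So $\beta\alpha$ is bijective.

The triple $(C\cup W,\overline W,V\cup W)$ satisfies the same hypotheses as $(C,W,V)$.
Hence $\beta$ followed by a further map is bijective, and $\beta$ is injective.
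It follows that $\beta$ and $\alpha$ are bijective.
\end{proof}

\subsection{Shortening an end}

\begin{lemma}\label{lemma:end}
Let $X$ be partially smooth, with $X\sm K$ connected and with a cylindrical end $E\subset X\sm K$.
Suppose that for every compact $C\subset X$, some dual pair is disjoint from $C\cup E$.
Then $\Pi(X_{<1})\to\Pi(X)$ is bijective.
\end{lemma}

\begin{proof}
Fix $0<r<1<R$.
Choose closed connected smooth hypersurfaces $Y\subset S^3\times(r,1)$ and $Y'\subset S^3\times(R,\infty)$, each separating the two ends of $E$.
To find them, take a regular level of a smooth approximation of the second coordinate, and select a component which meets a generic line between the ends an odd number of times.
Let $U$ and $U'$ be the inner components of $X\sm Y$ and $X\sm Y'$, so that
\[
X_{<r}\subset U\subset X_{<1}\subset X_{<R}\subset U'.
\]
Let $W=\overline{U'}\sm U$.
It is a compact connected smooth cobordism from $Y$ to $Y'$.

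The manifold $V=\overline U\cap E$ is connected and deformation retracts to a compact manifold.
So there is a link $\gamma\subset\inte V$ whose components normally generate $\pi_1V$.
Surgery on $\gamma$ makes $V$ simply connected.

Choose a handle decomposition of $W$ with handles of index $1$, $2$ and $3$ only.
The union of $Y\times I$ with the 1-handles is a boundary connected sum of $Y\times I$ with copies of $S^1\times D^3$.
Surgery on the core of such a copy, with either framing, replaces it by $D^2\times S^2$, and so replaces the 1-handle by a 2-handle.
The 3-handles are 1-handles relative to $Y'$, and can be treated in the same way.
This gives a link $\gamma'\subset\inte W$ such that $W_{\gamma'}$ has only 2-handles.

Since $E\simeq S^3$, it is spin.
Frame $\gamma\cup\gamma'$ so that the spin structure extends over the surgeries.
For $Z=U$, $X_{<1}$, $U'$ or $X$, let $\widehat Z$ be the result of surgery on the components of $\gamma\cup\gamma'$ which lie in $Z$.
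The surgery maps form a commutative diagram
\[
\begin{tikzcd}
\Pi(U)\ar[r]\ar[d]&\Pi(X_{<1})\ar[r]\ar[d,"\cong"]&\Pi(U')\ar[r]\ar[d]&\Pi(X)\ar[d,"\cong"]\\
\Pi(\widehat U)\ar[r]&\Pi(\widehat X_{<1})\ar[r]&\Pi(\widehat U')\ar[r]&\Pi(\widehat X).
\end{tikzcd}
\]
The two marked maps are bijective by Lemma~\ref{lemma:surgery}, applied to the simply connected open sets $S^3\times(0,1)$ and $E$.
The composition $\Pi(\widehat U)\to\Pi(\widehat U')$ is bijective by Lemma~\ref{lemma:handles}, applied to $W_{\gamma'}$ and $V_\gamma$.
The other hypotheses of these lemmas hold because the dual pairs can be chosen outside $E$, and because $X_{<1}\sm K$ and $\overline U\sm K=(X_{<r}\sm K)\cup V$ are connected.

Given $x\in\Pi(X)$, choose $R$ so large that $x$ comes from $\Pi(X_{<R})$, and hence from $\Pi(U')$.
The image of $x$ in $\Pi(\widehat X)$ then comes from $\Pi(\widehat U)$, and hence from $\Pi(\widehat X_{<1})$.
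So $x$ comes from $\Pi(X_{<1})$.

Suppose that $x,y\in\Pi(X_{<1})$ agree in $\Pi(X)$.
Choose $r$ and $R$ so that they come from $\Pi(X_{<r})$ and agree in $\Pi(X_{<R})$.
Their lifts to $\Pi(U)$ agree in $\Pi(\widehat U')$, hence in $\Pi(\widehat U)$, hence in $\Pi(\widehat X_{<1})$.
So $x=y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:end}]
The map $\Fm_c(X_{<1})\to\Fm_c(X)$ is an equivalence, since both are section spaces and $S^3\times[1,\infty)$ deformation retracts to $S^3\times[R,\infty)$ for all $R\ge1$.
So it suffices to show that $\cF(X_{<1})\to\cF(X)$ is an equivalence for one formal smoothing $\xi$ in each component of $\Fm_c(X_{<1})$.

Any $\xi\in\Fm_c(X_{<1})$ agrees with $\sigma$ near $A=X\sm\inte C$, for some compact connected submanifold $C\subset X_{<1}$.
Choose a small closed coordinate ball $K\subset\inte C$ with center $z$.
By Theorem~\ref{theorem:open}, $\xi|_{X\sm z}$ is homotopic rel $A$ to a genuine smoothing.
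Damping this homotopy near $z$, we may assume that $\xi$ is genuine on the connected set $X\sm K$.
Replace $E$ by $S^3\times(r,\infty)$, with $r<1$ so close to $1$ that this set misses $K$, and reparametrize it without moving the level $1$.

Lemma~\ref{lemma:end} now shows that $\cF(X_{<1})\to\cF(X)$ is bijective on $\pi_0$.
A point of $\cF(X_{<1})$ consists of a smoothing $\tau$ and a path from $d\tau$ to $\xi$.
The path identifies the map on $\pi_k$ at this point with the corresponding map for the smooth manifold $(X,\tau)$, at the canonical basepoint.
Since $\tau=\sigma$ outside a compact set, Lemma~\ref{lemma:end} applies to $(X,\tau)$ with $K=\emptyset$.
So this map is bijective for all $k\ge1$.
\end{proof}

\section{Smoothings of stabilized 4-manifolds}\label{section:stabilized}

\subsection{Restriction to a puncture}

Let $N$ be a connected topological 4-manifold without boundary, with a smoothing $\sigma$ outside a compact set.
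Assume that every compact subset of $N$ is disjoint from some dual pair.

Choose a point $z\in N$, and put $X=N\sm z$.
A punctured relatively compact coordinate ball around $z$ is a cylindrical end $E$ of $X$.
For $\Phi=\Sm$ or $\Fm$, let $\Phi'(X)$ consist of the families on $X$ which equal $\sigma$ outside a compact subset of $N$.
No condition is imposed near $z$.
Let
\[
\Phi(\infty)=\colim_r\Phi(S^3\times(r,\infty))
\]
be the space of germs at the end $E$.

\begin{lemma}\label{lemma:puncture}
The restriction map $\Sm'(X)\to\Sm(\infty)$ is a fibration.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be a $P$-family in $\Sm(\infty)$, and let $\tau$ be a lift over $P_0$.
After shrinking and reparametrizing $E$, we may assume that $\varepsilon$ is defined on $E$, and that $\tau=\varepsilon$ on $E$ over $P_0$.
Apply Lemma~\ref{lemma:local} to $\varepsilon$ and $S^3\times[1,2]\subset E$, and extend the resulting family $h$ to $X$ by the identity.
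The family $\rho^*\tau$ on $X_{<2}$ and the family $h^*\varepsilon$ on $S^3\times(1,\infty)$ agree on the overlap.
Glue them and push forward by $h$.
This gives a lift of $\varepsilon$ near $P_0$ which extends $\tau$, so the map is a microfibration.

Now let $\varepsilon$ be a $Q$-family defined on $E$, let $q_0\in Q$, and choose $h$ as above with $P_0=\{q_0\}$.
Let $T=\Sm_c(X_{<1})$, formed using $\varepsilon_{q_0}$ on $E$ and $\sigma$ near the ends of $N$.
For $\tau\in T$, glue $\tau$ to $h_q^*\varepsilon_q$ across $S^3\times1$, near which both equal $\varepsilon_{q_0}$.
Let $j(q,\tau)$ be the pushforward of the result by $h_q$.

The map $h_q^*$ identifies the fiber over $\varepsilon_q$ with $\Sm_c(X)$, formed using $h_q^*\varepsilon_q$ on $E$.
Under this identification, $j_q$ is the inclusion $\Sm_c(X_{<1})\to\Sm_c(X)$.
It is an equivalence by Proposition~\ref{proposition:end}, whose hypothesis holds because $E$ is relatively compact in $N$.
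Lemma~\ref{lemma:criterion}(2) completes the proof.
\end{proof}

We can now prove the main theorem in its general form.

\begin{theorem}\label{theorem:general}
Let $N$ be a connected topological 4-manifold without boundary, with a smoothing outside a compact set.
If every compact subset of $N$ is disjoint from some dual pair, then $d\colon\Sm_c(N)\to\Fm_c(N)$ is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
Fix $\xi\in\Fm_c(N)$.
We must show that the homotopy fiber $\cF(N)$ over $\xi$ is weakly contractible.
Choose $z$ in the complement of a compact set outside which $\xi=\sigma$, and put $X=N\sm z$.
Consider the diagram
\[
\begin{tikzcd}
\Sm_c(X)\ar[r]\ar[d]&\Sm'(X)\ar[r]\ar[d]&\Sm(\infty)\ar[d]\\
\Fm_c(X)\ar[r]&\Fm'(X)\ar[r]&\Fm(\infty),
\end{tikzcd}
\]
whose left terms are the fibers over the germ of $\sigma$.
The top row is a homotopy fiber sequence by Lemma~\ref{lemma:puncture}, and the bottom row is one by damping.

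The right vertical map is an equivalence, by Theorem~\ref{theorem:open} for the manifolds $S^3\times(r,\infty)$.
The middle one is the colimit of the maps $\Sm(X\rel A)\to\Fm(X\rel A)$, where $A=N\sm\inte C$ and $C$ runs over an exhaustion of $N$ by compact connected submanifolds.
Each $C\sm z$ is connected and noncompact, so these maps are also equivalences by Theorem~\ref{theorem:open}.

Therefore the left vertical map is an equivalence, and $\cF(N\sm z)$ is weakly contractible.
By Theorem~\ref{theorem:circles} for the 0-disk $z$, so is $\cF(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $M_\infty=\bigcup_gM_g$.
Each compact subset misses one of the $S^2\times S^2$ summands, and $\Phi_c(M_\infty)=\colim_g\Phi_\partial(M_g)$ for $\Phi=\Sm$ and $\Fm$.
Apply Theorem~\ref{theorem:general} to $M_\infty$.
\end{proof}

\subsection{Bundles, automorphisms and embeddings}

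\begin{proof}[Proof of Corollary~\ref{corollary:bundles}]
We prove a relative statement: if a formal smoothing of $\cM$ is genuine over a subpolyhedron $B_0\subset B$, then on some $\cM_g$ it is homotopic rel $B_0$ to a genuine one.

Triangulate $(B,B_0)$ and proceed one simplex at a time.
Suppose that the structure is genuine over the boundary of a simplex.
A trivialization of $\cM$ over the simplex turns it into a family in $\Fm_c(M_\infty)$ whose boundary lies in $\Sm_c(M_\infty)$.
By Theorem~\ref{theorem:main}, this family deforms rel boundary into $\Sm_c(M_\infty)$.
The deformation is supported in some $M_g$, and it extends over the remaining simplices by homotopy extension.
There are finitely many simplices, so the relative statement follows.

A fiberwise smoothing which is standard near the boundary is a smooth bundle structure, by Lemma~\ref{lemma:local}.
Taking $B_0=\emptyset$ proves (1).

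For (2), apply the relative statement to $\cM\times I\to B\times I$, with the smoothing of $\cM$ over $B\times0$ and the pullback under $f$ of that of $\cM'$ over $B\times1$.
We obtain a smooth bundle structure on $\cM_g\times I$ joining their stabilizations.
A smooth bundle over $B\times I$ is isomorphic to the product of $I$ with its restriction to $B\times0$.
Such an isomorphism is a fiberwise isotopy $h_t$ of $\cM_g$, starting at the identity, such that the stabilization of $f$ composed with $h_1$ is an isomorphism of smooth bundles.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:morlet}]
Let $\sigma$ be the smoothing of $M_\infty$.
By \eqref{equation:ehresmann}, the map $\Homeo_c(M_\infty)\to\Sm_c(M_\infty)$ given by $f\mapsto f_*\sigma$ is a fibration.
Its fiber over $\sigma$ is $\Diff_c(M_\infty)$, so it identifies $\Homeo_c(M_\infty)/\Diff_c(M_\infty)$ with a union of components of $\Sm_c(M_\infty)$.
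The first assertion now follows from Theorem~\ref{theorem:main}.

For $M=D^4$, the manifold $M_\infty$ is parallelizable.
So $\Fm_\partial(M_g)$ is equivalent to the space of based maps $M_g/\partial M_g\to\TOP(4)/\OO(4)$.
The source is obtained from a wedge of $2g$ two-spheres by attaching a 4-cell along a sum of Whitehead products, and the suspension of this attaching map is null-homotopic.
For $k\ge1$, this gives exact sequences
\[
0\to\pi_{k+4}(\TOP(4)/\OO(4))\to\pi_k\Fm_\partial(M_g)\to\pi_{k+2}(\TOP(4)/\OO(4))^{2g}\to0.
\]
Stabilization is induced by the degree one map which collapses the last summand.
It acts as the identity on the left term and as the inclusion of the first $2g$ factors on the right.
Passing to the colimit gives the stated sequence.
\end{proof}

\subsubsection*{Embedding spaces}

The restriction fibrations of Section~\ref{section:circles} can now be used in the opposite direction, with an arbitrary 4-manifold in place of a thickened circle.
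For example, $H$ below may be any disk bundle over a closed connected surface, and no geometric dual is required.

\begin{corollary}\label{corollary:embeddings}
Suppose that $M$ is smooth, and let $\sigma$ be the smoothing of $M_\infty$.
Let $H$ be a compact connected smooth 4-manifold with nonempty connected boundary.
Then
\[
\Emb^s(H,M_\infty)\longrightarrow\Emb^t(H,M_\infty)\xrightarrow{\ e\mapsto e^*\sigma\ }\Fm(H)
\]
is a homotopy fiber sequence over $\sigma_H$.
\end{corollary}

\begin{proof}
Theorem~\ref{theorem:general} applies to $M_\infty$, and to $M_\infty\sm e(H)$ for every $e\in\Emb^t(H,M_\infty)$.
By \eqref{equation:restriction-compact}, the map $\Sm_c^H(M_\infty)\to\Fm_c^H(M_\infty)$ is therefore an equivalence, and it covers the equivalence $\Sm_c(M_\infty)\to\Fm_c(M_\infty)$.
Both projections are fibrations, the first by \eqref{equation:ehresmann} and the second by construction.
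So their fibers over $\sigma$ are equivalent.
These fibers are $\Emb^s(H,M_\infty)$ and the homotopy fiber in the statement.
\end{proof}

\end{document}
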